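# Positive Sasakian and Sasaki–Einstein structures on simply connected 5-manifolds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine all closed simply connected 5-manifolds that admit a positive Sasakian structure. We construct Sasaki–Einstein metrics on $k(S^2\times S^3)\,\#\,gM_2$ for all $k$ and $g$. We also show that the second Betti number of a simply connected Sasaki–Einstein 5-manifold is bounded if its second homology has a torsion element of order at least 3. This decides the existence of Sasaki–Einstein metrics on all but finitely many simply connected 5-manifolds.

## 1. Introduction

All manifolds are closed. Let $M_\infty=S^2\times S^3$, and let $M_m$ be the simply connected spin 5-manifold with $H_2=(\mathbb Z/m)^2$.

A quasi-regular positive Sasakian structure on a 5-manifold $L$ is a Seifert bundle $L\to(S,\Delta)$ with ample Chern class over a log del Pezzo orbifold. Following Kollár, we call it *pre-SE* if its Chern class is proportional to $-(K_S+\Delta)$. Kollár asked for a description of all manifolds that are Seifert bundles over log Fano orbifolds [K1, Problem 1.2(1)].

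### Previous results

Let $L$ be simply connected, and put $k=b_2(L)$.

* The main theorem of Kollár [K1, 1.4] says that if $L$ is positive Sasakian, then $\operatorname{tors}H_2(L)$ is one of
$$(\mathbb Z/m)^2\ (m\ge1),\quad (\mathbb Z/2)^{2g},\quad (\mathbb Z/3)^4,\ (\mathbb Z/3)^6,\ (\mathbb Z/3)^8,\quad (\mathbb Z/4)^4,\quad (\mathbb Z/5)^4 .$$
* For torsion $(\mathbb Z/m)^2$, he proved that $k\le 8$ if $m\ge12$, and that $k\ge1$ if $30\mid m$ [K1, 1.6, 1.8]. He later proved that $k=0$ for $(\mathbb Z/5)^4$ and $(\mathbb Z/3)^8$, and that $k\le1$ for $(\mathbb Z/4)^4$ [K2, Theorem 7].
* Every $kM_\infty$ is Sasaki–Einstein [K3]. Torsion-free non-spin positive examples are in [vC], and further Sasaki–Einstein examples are in [BG, BN].
* Park and Won [PW], completing work of Boyer, Galicki and Kollár, settled the case $k=0$. Every spin rational homology sphere allowed by the restrictions above is Sasaki–Einstein.
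* Park conjectured that $kM_\infty\#gM_2$ is Sasaki–Einstein for $k\le8$ and $g\ge2$; see [JKPW, Conjecture 1.2]. This is known for $k\le2$ [K1, PW, JKPW].

### New results

**Theorem A.** *A simply connected 5-manifold $L$ admits a positive Sasakian structure if and only if $w_2(L)$ has an integral lift and $H_2(L,\mathbb Z)$ occurs in the table below. If $L$ is spin, the structure can be chosen pre-SE.*

| torsion subgroup | rank $k$ |
|---|---|
| $0$, or $(\mathbb Z/2)^{2g}$ with $g\ge1$ | arbitrary |
| $(\mathbb Z/3)^2,\ (\mathbb Z/4)^2,\ (\mathbb Z/5)^2,\ (\mathbb Z/3)^4$ | arbitrary |
| $(\mathbb Z/m)^2$ with $m\ge6$, $30\nmid m$ | $0\le k\le8$ |
| $(\mathbb Z/m)^2$ with $30\mid m$ | $1\le k\le8$ |
| $(\mathbb Z/3)^6,\ (\mathbb Z/4)^4$ | $0,1$ |
| $(\mathbb Z/3)^8,\ (\mathbb Z/5)^4$ | $0$ |

This solves Kollár's problem for simply connected 5-manifolds. The next theorem proves Park's conjecture and removes its restriction $k\le 8$.

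**Theorem B.** *For all $k\ge0$ and $g\ge1$, the manifold $kM_\infty\#gM_2$ admits a Sasaki–Einstein metric.*

**Theorem C.** *There is a constant $k_0$ such that $b_2(L)\le k_0$ for every simply connected Sasaki–Einstein 5-manifold $L$ whose second homology has a torsion element of order at least $3$.*

Kollár observed in [K2] that all known topological obstructions to Sasaki–Einstein metrics in dimension 5 follow from the pre-SE condition. Theorems A and C give infinitely many simply connected pre-SE 5-manifolds with no Sasaki–Einstein metric.

**Corollary D.** *Outside the second row of the table, a simply connected 5-manifold admits a Sasaki–Einstein metric if and only if it is spin and occurs in the table. In the second row only finitely many manifolds do. They include $kM_\infty\#M_m$ for $m=3,4,5$, $k\le8$, and $kM_\infty\#2M_3$ for $k\le1$.*

We do not compute $k_0$, and the remaining finitely many cases in the second row are left open.

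## 2. Preliminaries

### 2.1. Topology

A positive Sasakian structure can be perturbed to a quasi-regular one [BG, Chapter 7]. Let $L\to(S,\Delta)$ be such a structure, with $L$ simply connected and $\Delta=\sum(1-1/m_i)D_i$. Then $S$ is rational and $(S,\Delta)$ is locally toric. By [K1, 5.7, 6.3], at most one $D_i$ is nonrational, and
$$H_2(L,\mathbb Z)=\mathbb Z^{\rho(S)-1}\oplus\bigoplus_i(\mathbb Z/m_i)^{2g(D_i)}.\tag{1}$$
We denote the nonrational component by $C$, its genus by $g$ and its multiplicity by $m$.

The first Chern class of the contact distribution is an integral lift of $w_2(L)$. By Smale and Barden [Sm, Ba], a simply connected 5-manifold with such a lift is determined by $H_2$ and by whether it is spin. It can be non-spin only if $k\ge1$.

Call an orbifold line bundle *faithful* if every isotropy group acts faithfully on its fibre. Its circle bundle is then a manifold. Write $K^{\rm orb}$ for the orbifold canonical bundle.

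**Lemma 2.1.** *Let $(S,\Delta)$ be a log del Pezzo orbifold with $\pi_1^{\rm orb}=1$ and $K^{\rm orb}$ faithful. Write $-K^{\rm orb}=I\ell$ with $\ell$ primitive and $I>0$.*

1. *The circle bundle of $\ell$ is simply connected, spin and pre-SE. It is Sasaki–Einstein if $(S,\Delta)$ is Kähler–Einstein.*
2. *Suppose that $I$ is odd, that $\rho(S)\ge2$, and that the locus of points with isotropy of even order has fewer than $\rho(S)$ connected components. Then there is also a simply connected non-spin positive Sasakian manifold over $(S,\Delta)$.*

*Proof.* The group $\Lambda=\operatorname{Pic}^{\rm orb}=H^2_{\rm orb}(\mathbb Z)$ is free of rank $\rho(S)$. The circle bundle $L'$ of a primitive faithful class $\ell'$ is simply connected. By the Gysin sequence, $H^2(L',\mathbb Z)=\Lambda/\mathbb Z\ell'$, and $w_2(L')$ is the reduction of $K^{\rm orb}$. This gives (1); its last assertion is the Kobayashi–Boyer–Galicki construction [K1, 1.1].

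For (2), the sign by which the isotropy involution acts on a line bundle is locally constant on the even-order locus. So we can choose $\lambda\in\Lambda$ on which all these involutions act trivially, with $\lambda\not\equiv0,\ell\pmod2$. After changing $\lambda$ modulo $2\Lambda$, we may assume that $\ell,\lambda$ are part of a basis.

Let $b$ be the odd part of the least common multiple of the isotropy orders, and let $a$ be a large prime. Then $\ell'=a\ell+b\lambda$ is primitive and ample. It is faithful, because each isotropy subgroup of prime order acts on it as on $a\ell$. Finally $K^{\rm orb}\equiv\ell\not\equiv0,\ell'\pmod 2$, so $L'$ is not spin. ∎

We use two elementary facts to check the hypotheses.

**(F1)** Describe a toric orbifold germ by lattice vectors $w,w'$, the primitive ray generators times the branching multiplicities. If $w-w'$ is primitive, then $K^{\rm orb}$ is faithful there. Indeed, the isotropy group is $\mathbb Z^2/\langle w,w'\rangle$, and $\lambda w+\lambda'w'$ acts with determinant $e^{2\pi i(\lambda+\lambda')}$.

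**(F2)** Let $p(x)$ be nonconstant and squarefree. The complement of $y^2=p(x)$ in $\mathbb C^2$ has fundamental group $\mathbb Z$. If $p(0)\neq0$, its complement in $\mathbb C^*\times\mathbb C$ has fundamental group $\mathbb Z^2$. Both groups are generated by meridians. This follows from the Zariski–van Kampen theorem: a simple branch point identifies the two meridians in a fibre, and the braid monodromy around $x=0$ is trivial.

### 2.2. Valuations and stability

A *valuation* means a positive integer multiple of $\operatorname{ord}_E$, for a prime divisor $E$ over the surface. We write $A_B(v)$ for its log discrepancy with respect to $B$, and $A(v)$ when $B=0$. If $K+B\equiv0$, we also write $B$ for its crepant transforms on other models; these have the same function $A_B$. We use the following standard facts [KM].

**(F3)** Let $G$ be a curve that is smooth at a smooth point $p$. Let $D\ge0$ not contain $G$, and suppose $(D\cdot G)_p\le t$. By inversion of adjunction, $v(D)\le tA_G(v)$ for all $v$ centred at $p$.

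**(F4)** On a toric germ with boundary $\Theta_1+\Theta_2$, the number $A_{\Theta_1+\Theta_2}(v)$ is a nonnegative integer. It vanishes exactly when $v$ is monomial. If $\Gamma$ is effective away from $\Theta_1\cup\Theta_2$, then $A_\Gamma$ is convex on the cone of monomial valuations, because $v(f)$ is a minimum of linear functions of $v$.

For a log del Pezzo pair, put $P=-(K_S+\Delta)$ and
$$\mathsf S(\operatorname{ord}_E)=\frac1{P^2}\int_0^{\tau(E)}\operatorname{vol}(P-tE)\,dt,\qquad \delta=\inf_v \frac{A_\Delta(v)}{\mathsf S(v)},$$
where $\tau(E)$ is the pseudoeffective threshold. The number $\mathsf S(v)$ is also the limit of the maximal values of $v$ on basis type divisors, and $\mathsf S(\operatorname{ord}_E)\ge\tau(E)/3$ [BJ].

If $\delta>1$, the orbifold is Kähler–Einstein. If it is Kähler–Einstein, then $\delta\ge1$. See [BJ, LTW], and [JKPW, §2] for this formulation.

## 3. Proof of Theorem B

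We use a toric surface with one non-toric branch curve and with large multiplicities along the toric boundary. Stability then reduces to an open condition on a barycentre.

For a valuation $v$ of $\mathbb C(x,y)$, put $\bar v=(v(x),v(y))$. Let $A_\partial(v)$ be its log discrepancy with respect to the full toric boundary. This does not depend on the toric model.

**Lemma 3.1.** *Let $s$ be a nonzero Laurent polynomial whose exponents lie in a coordinate rectangle with side lengths summing to $d>0$. Then*
$$v(s)\le\min_{\chi\in\operatorname{supp}s}\langle\chi,\bar v\rangle+dA_\partial(v).$$

*Proof.* Take a smooth complete toric surface $Z$ whose fan refines the normal fan of the Newton polygon. The closure $H$ of $(s=0)$ contains no torus fixed point, and $v(H)=v(s)-\min\langle\chi,\bar v\rangle$. The multiplicities of $H$ in the torus are at most $d$, and so are its intersection numbers with the boundary curves. Using (F3) along the boundary, we see that $(Z,\partial+H/d)$ is log canonical. This is the assertion. ∎

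**Step 1: a Calabi–Yau pair.** Put $n=g+1$. Let $T=\mathbb P(1,1,n)$ have rays
$$e=(0,1),\qquad p=(1,0),\qquad q=(-1,-n),$$
with corresponding curves $\Sigma,F_p,F_q$. Let $\sigma$ be the cone spanned by $p$ and $q$. Let $C$ be the closure of the zero set of
$$f=y^2+y-x^{2n}.$$
It is smooth of genus $g$, misses the vertex of $T$, and meets $F_p+F_q$ transversally.

Put $B=\frac12C+F_p+F_q$, so that $K_T+B\equiv0$. Since $(T,C+F_p+F_q)$ is log canonical,
$$A_B(v)\ge\tfrac12A_{F_p+F_q}(v)=\tfrac12\big(A_\partial(v)+v(\Sigma)\big).\tag{2}$$
Here $v(\Sigma)$ is computed on $T$. Note that
$$\bar v=v(\Sigma)e+v'\quad\text{with }v'\in\sigma.\tag{3}$$

**Step 2: a polygon.** The triangle
$$\{\chi:\ \langle\chi,e\rangle\ge0,\ \langle\chi,p\rangle\ge-1,\ \langle\chi,q\rangle\ge-1\}$$
has vertices $(\pm1,0)$ and $(-1,2/n)$. Its barycentre pairs to $-1/3$ with both $p$ and $q$.

Choose points $u_0=p,u_1,\dots,u_k,u_{k+1}=q$, with strictly decreasing second coordinates, on a strictly convex arc just beyond the segment $[p,q]$. If the arc is close enough to the segment, then
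$$Q_\infty=\{\chi:\ \langle\chi,e\rangle\ge0,\ \langle\chi,u_i\rangle\ge-1\text{ for all }i\}$$
has $k+3$ sides, and its barycentre still pairs negatively with $p$ and $q$.

We claim that for large primes $N$ there are lattice points $w_i=Nu_i+o(N)$ such that
$$w_0=(2\mu,2)\ \text{ with }\mu\in\mathbb Z,\qquad w_{k+1}=Nq,\qquad w_i-w_{i+1}\text{ is primitive for all }i.$$
First fix the second coordinates, taking that of $w_1$ odd if $k\ge1$. Their consecutive differences $d_i$ are nonzero and $O(N)$. By inclusion–exclusion, the gaps between integers coprime to $2d_i$ are $o(N)$. So we can choose the first coordinates for $i=k,\dots,0$ in turn, making each difference coprime to $d_i$.

At the last step the parity of the difference is prescribed. If $k=0$ it must be odd, which is no obstacle. If $k\ge1$, then $d_0$ is odd, so both parities are available. This proves the claim.

For large $N$, the polygon
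$$Q=\{\chi:\ \langle\chi,e\rangle\ge0,\ \langle\chi,w_i\rangle\ge-1\text{ for all }i\}$$
has $k+3$ sides, because $NQ\to Q_\infty$. It lies in a rectangle with side lengths summing to some $d<1/2$. Its barycentre $\beta$ satisfies
$$\langle\beta,e\rangle<\tfrac12,\qquad\langle\beta,p\rangle<0,\qquad\langle\beta,q\rangle<0.\tag{4}$$

**Step 3: the orbifold.** Write $w_i=m_iv_i$ with $v_i$ primitive, so that $v_0=(\mu,1)$. Let $S$ be the toric surface with rays $e,v_0,\dots,v_{k+1}$, and let $D_i$ correspond to $v_i$. Then $\rho(S)=k+1$. Put
$$\Delta=\tfrac12C+\sum_{i\ge1}\Big(1-\frac1{m_i}\Big)D_i .$$
The curve $D_0$ is not a branch curve.

The crepant transform of $B$ on $S$ is $\frac12C+\frac12D_0+\sum_{i\ge1}D_i$. Therefore $-(K_S+\Delta)$ is represented by
$$P=B-\Delta=\tfrac12D_0+\sum_{i\ge1}D_i/m_i .$$
This toric divisor has polygon $Q$, so it is ample.

The curve $C$ meets $\bigcup D_i$ at the two fixed points on $D_0$, and transversally at two non-fixed points of $D_{k+1}$. It meets $\bigcup D_i$ nowhere else. At the two points of $D_{k+1}$ the multiplicities $2$ and $N$ are coprime, so (F1) applies. We check the two fixed points.

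* In the quotient chart of the cone $(e,v_0)$ we have $x=u^\mu$ and $y=us$. There $C$ has equation $s+us^2-u^{2n\mu-1}=0$. Take the left side as a new semi-invariant coordinate. The germ becomes toric with vectors $2e$ and $v_0$, whose difference is primitive.
* Write $v_1=(a,-b)$, where $b>0$ and $na+b\ge0$. In the chart of $(v_0,v_1)$ we have $x=s^\mu u^a$ and $y=su^{-b}$. There $C$ has equation $s+u^b-s^{2n\mu-1}u^{2(na+b)}=0$. Again we can replace $s$ by the left side. The germ becomes toric with vectors $2v_0=w_0$ and $w_1$.

The other fixed points have vectors $(w_i,w_{i+1})$ or $(Nq,e)$. All the differences are primitive. So $(S,\Delta)$ is an orbifold and $K^{\rm orb}$ is faithful.

**Step 4: the fundamental group.** By (F2), $\pi_1^{\rm orb}$ is abelian and is generated by the meridians $\alpha$ of $x=0$ and $\gamma$ of $C$. The meridian of $D_i$ is $v_i(x)\alpha+v_i(f)\gamma$. The curves $C$, $D_0$ and $D_{k+1}$ give the relations
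$$2\gamma=0,\qquad\mu\alpha+\gamma=0,\qquad N(\alpha+2n\gamma)=0 .$$
The even number $2\mu=N+o(N)$ is coprime to the prime $N$. Hence $\alpha=\gamma=0$.

**Step 5: stability.** Sections of $jP$ are Laurent polynomials $s$ with exponents in $jQ$. Such a section vanishes along $v$ to order $v(s)+jv(P)$. By Lemma 3.1, the subspace $\{s: v(s)\ge\lambda\}$ lies in the span of the monomials $\chi$ with $\langle\chi,\bar v\rangle\ge\lambda-jdA_\partial(v)$. Averaging the jumping numbers and letting $j\to\infty$, as in the toric computation of [BJ], gives
$$\mathsf S(v)\le v(P)+\langle\beta,\bar v\rangle+dA_\partial(v).$$
Since $A_\Delta(v)=A_B(v)+v(P)$, equations (2) and (3) yield
$$A_\Delta(v)-\mathsf S(v)\ \ge\ (\tfrac12-d)A_\partial(v)+\big(\tfrac12-\langle\beta,e\rangle\big)v(\Sigma)-\langle\beta,v'\rangle .$$
By (4), the right side is at least $c\,(A_\partial(v)+|\bar v|)$ for some $c>0$ independent of $v$. Also $A_\Delta(v)\le A(v)\le A_\partial(v)+c'|\bar v|$ for a constant $c'$. Hence $\delta>1$.

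Lemma 2.1 and (1) now give a Sasaki–Einstein metric on $kM_\infty\#gM_2$. ∎

## 4. The remaining constructions

In this section we realize the groups $H_2=\mathbb Z^k\oplus(\mathbb Z/m)^{2g}$ with $k\ge1$. The orbifolds in 4.1 and 4.2 are familiar (see [K1, K2, BN]). We include the short verifications because we need all parameter values and the non-spin versions.

### 4.1. The case $g=1$, $1\le k\le8$

Let $S$ be the blow-up of $\mathbb P^2$ at $k$ general points. Let $C\in|-K_S|$ be smooth, and put $\Delta=(1-1/m)C$.

The fundamental group of the complement of a smooth plane cubic is generated by a meridian, and an exceptional curve kills that meridian. So $\pi_1^{\rm orb}=1$. The bundle $-K^{\rm orb}$ is faithful. It is primitive, since it has degree $1/m$ on a $(-1)$-curve. Both parts of Lemma 2.1 apply.

For $m\ge3$ the orbifold is Kähler–Einstein. To see this, let $\mathsf S_0$ be the $\mathsf S$-function of $-K_S$. Every smooth del Pezzo surface has $\delta\ge21/25$ [A+, Chapter 2], so
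$$\mathsf S_0(v)\le\tfrac{25}{21}\big(v(C)+A_C(v)\big).$$
We also have $\mathsf S_0(\operatorname{ord}_C)=1/3$ and $C^2\le8$. Applying (F3) to basis type divisors gives
$$\mathsf S_0(v)\le\tfrac13v(C)+8A_C(v)$$
for $v$ centred on $C$. For other $v$ this follows from the first inequality.

Combining the two inequalities with weights $3/4$ and $1/4$ gives $\mathsf S_0(v)\le\frac{41}{42}(v(C)+3A_C(v))$. Since $\mathsf S=\mathsf S_0/m$ and $A_\Delta(v)=A_C(v)+v(C)/m$, we get $\delta\ge42/41$.

### 4.2. The case $k=1$, $(m,g)=(2,g),(3,2),(3,3),(4,2)$

Take the link of
$$t^mx+y^2+x^{2g+2}+z^{2g+2}=0,$$
where $(x,z,y,t)$ have weights $(m,m,m(g+1),2g+1)$. It is simply connected. The base is
$$S=(ux+y^2+x^{2g+2}+z^{2g+2}=0)\subset\mathbb P(1,1,g+1,2g+1),$$
with branch curve $C=(u=0)$ of genus $g$ and multiplicity $m$. The only other point with isotropy is the singular point $(0:0:0:1)$, which has odd order $2g+1$.

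The curve $(x=0)$ has two components and its complement is $\mathbb C^2$, so $\rho(S)=2$. The index is $I=2g+1-m(g-1)$, which equals $3,2,1,1$ in the four cases. Thus Lemma 2.1(1) always applies, and Lemma 2.1(2) applies except for $(3,2)$.

For $m\ge3$ the orbifold is Kähler–Einstein. We have $-(K_S+\Delta)\equiv\frac Im\mathcal O(1)$ and $\frac23\cdot\frac Im<\frac12$. By the Nadel–Demailly–Kollár criterion [DK], it suffices to show that $(S,\Delta+\lambda D)$ is klt for all $\lambda<1/2$ and all effective $D\equiv\mathcal O(1)$. Note that $D\cdot\mathcal O(2g+1)=2$.

* Along $C$ use (F3), together with $D\cdot C=2$ and $\operatorname{ord}_CD\le1/5$.
* At any smooth point, $\operatorname{mult}D\le2$. This follows by intersecting with curves pulled back from $|\mathcal O(2g+1)|$ under the finite projection to $\mathbb P(1,1,2g+1)$.
* In the chart at the singular point, $\operatorname{mult}D\le2$. This follows by intersecting with a general curve $z=\alpha x$.

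### 4.3. Arbitrary rank

Let $k\ge1$, and let $(m,g)$ be one of
$$(2,g),\ (3,0),\ (3,1),\ (4,1),\ (5,1),\ (3,2).$$
Put $h=2g+1$ and $a=1-1/m$. On $T=\mathbb P(1,2,h)$ take $G=(x=0)$ and the genus $g$ curve $C=(z^2=y^h+x^{2h})$. They meet transversally at one smooth point. In all the listed cases,
$$M=-(K_T+aC+G)\equiv(h+2-2ah)\,G$$
is ample.

Choose a large $s\equiv1\pmod m$ that is divisible by every prime dividing $2h$ but not $m$. Put
$$q=ms,\qquad b=(m-1)s+1.$$
Then $m\mid b$, and every prime dividing $2h$ divides $q$.

Let $\pi:S\to T$ consist of two operations:

* the weighted blow-up of $C\cap G$ whose exceptional curve $R$ has $\operatorname{ord}_RG=b$ and $\operatorname{ord}_RC=1$;
* the blow-ups of $k-1$ general points of $G$, with exceptional curves $E_j$.

Let $G'$ be the strict transform of $G$, and put $\Delta=aC+(1-1/q)G'$. Then $\rho(S)=k+1$. Since $b/q=a+1/q$,
$$-(K_S+\Delta)\equiv\pi^*M+\tfrac1qG'+aR=\pi^*M+\tfrac1q\Big(\pi^*G-R-\sum E_j\Big).$$
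The second expression is positive on $R$ and on each $E_j$. Its degree on $G'$ is at least $M\cdot G-k/q>0$. The first expression is big and is positive on every other curve. So $-(K_S+\Delta)$ is ample.

The two toric germs on $R$ have vectors $\{(q,0),(b,1)\}$ and $\{(b,1),(0,m)\}$. The germs at the two coordinate points of $G$ have vectors $\{q(-2,-h),(1,0)\}$ and $\{q(-2,-h),(0,1)\}$. All four differences are primitive, so $K^{\rm orb}$ is faithful.

By (F2), $\pi_1^{\rm orb}$ is generated by the meridian $\gamma$ of $C$, and $\gamma^m=1$. The meridian of $R$ is $\gamma^{1-2hb}=\gamma$. Hence $\pi_1^{\rm orb}=1$, and Lemma 2.1(1) applies.

Since $q$ is even and $K^{\rm orb}$ is faithful, $I$ is odd. The even-order locus is $G'$ when $m$ is odd, and $G'\cup C$ when $m$ is even. So Lemma 2.1(2) applies unless $m$ is even and $k=1$.

## 5. The rank bounds

Let $(S,\Delta)$ be a log del Pezzo orbifold with cyclic isotropy groups and with a nonrational branch curve $C$. The following notation is also used in Section 7.

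Let $\pi:X\to S$ be the minimal resolution, and write $K_X+\Delta_X=\pi^*(K_S+\Delta)$. Then $\Delta_X$ is effective with simple normal crossing support, and $P=-(K_X+\Delta_X)$ is nef and big. Let $c_R$ be the coefficient of a curve $R$ in $\Delta_X$.

Call $R$ *visible* if $\pi$ does not contract it. In that case $c_R=1-1/m_R$ for an integer $m_R\ge1$, and we put $w_R=m_R\operatorname{ord}_R$. For a smooth rational curve $R$, adjunction gives
$$P\cdot R=2+(1-c_R)R^2-(\Delta_X-c_RR)\cdot R.\tag{5}$$
In particular, $R^2>-2m_R$ if $R$ is visible.

Let $H\equiv P$ be the pull-back of a general ample effective $\mathbb Q$-divisor, and put $\Gamma=\Delta_X+H$. Then $K_X+\Gamma\equiv0$. For each of the finitely many visible curves $R$ considered below, $H$ meets $R$ at general points and
$$A_\Gamma(w_R)=1.\tag{6}$$

**Proposition 5.1.** *If $g=1$ and $m\ge6$, then $\rho(S)\le9$.*

*Proof.* **Step 1: a weak del Pezzo model.** Since $X$ is rational, $K_X+C\sim Z\ge0$, and $Z$ does not contain $C$. As $Z\cdot C=0$, it is disjoint from $C$.

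Suppose $Z\ne0$. Then $Z$ is not nef, because otherwise its product with the big divisor $-K_X-(1-1/m)C$ would be both positive and equal to $-Z^2$. So $Z$ contains a $(-1)$-curve, which we contract.

Repeating this gives $\sigma:X\to X_0$, an isomorphism near $C$, with $C\in|-K_{X_0}|$ and $Z=K_{X/X_0}$. The curve $C$ is big on $X_0$, so $d=C^2\ge1$ and $\rho(X_0)=10-d$. We may therefore assume $X\neq X_0$.

**Step 2: a very singular anticanonical divisor.** We lift a section from $C$, as in Shokurov's theory of complements. Write $\Delta_X=(1-1/m)C+N$. Since $C$ is nef, $P'=-(K_X+\frac56C+N)$ is nef and big. Kawamata–Viehweg vanishing gives
$$H^1\big(X,-5Z-\lfloor6N\rfloor\big)=H^1\big(X,K_X+\lceil6P'\rceil\big)=0 .$$
The divisor $C-5Z-\lfloor6N\rfloor$ has degree at least $6P'\cdot C>0$ on $C$. So it has a section that does not vanish identically on $C$. Thus there is $D\in|-K_{X_0}|$, not containing $C$, with $\sigma^*D\ge5Z+\lfloor6N\rfloor$.

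Put $h(R)=5A(R)-\operatorname{ord}_R D$, with the log discrepancy taken over $X_0$. Every curve $R\ne C$ on $X$ satisfies
$$h(R)+\lfloor6c_R\rfloor\le5.\tag{7}$$
When a node of the total transform of $D$ is blown up, the two values of $h$ add. When a smooth point of its support is blown up, $h$ increases by 5.

Resolve the pencil $\langle C,D\rangle$ by $d$ blow-ups along $C$. This gives a relatively minimal rational elliptic surface $Y\to X_0$, with a fibre $\Phi$ lying over $D$. Let $s$ be the number of points of $C\cap D$. Over each of them the exceptional locus is a chain consisting of a section followed by $(-2)$-curves.

Since $X\ne X_0$, (7) shows that $D$ has a point of multiplicity at least 5 outside $C$. So $\Phi$ has Kodaira type $IV^*$, $III^*$ or $II^*$. It has $r=7,8,9$ components respectively. Let $G$ be its central component.

Suppose that $Y\to X_0$ contracts $G$. Then it also contracts a whole arm that ends in a component of multiplicity one, so $d\ge4$. Outside $C$, at most one point of multiplicity at least 5 remains. It is a node with $h$-values $(2,3)$ or $(1,3)$. By (7), $\sigma$ consists of at most two blow-ups, and $\rho(X)\le8$.

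Assume from now on that $G$ is not contracted. Then each point of $C\cap D$ lies on exactly one component of $D$. Let $e$ be the number of visible $\sigma$-exceptional curves. Let $b$ be the number of visible components of $D$ that are disjoint from $C$. At most $s+b$ components of $D$ are visible, and $Y\to X_0$ contracts at most $d-s$ components of $\Phi$. Therefore
$$\rho(S)\le10-r+b+e.\tag{8}$$
A curve counted by $b$ has $R^2\le-2$. So $m_R\ge2$ by (5), and $h(R)\le2$ by (7).

**Step 3: type $IV^*$.** Here $h(G)=2$, and each arm has $h$-values $3,4$. So $b\le1$ and $e\le3$, and (8) gives $\rho(S)\le7$.

**Step 4: type $III^*$.** Here $h(G)=1$. The two long arms have $h$-values $2,3,4$, and the short arm has $h$-value $3$. If all blow-ups permitted by (7) are made, the arms, read outwards from $G$, become
$$5,4,3,5,\mathbf 2,5,\mathbf 3,\mathbf 4\qquad\text{and}\qquad5,4,\mathbf 3 .$$
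Bold entries are the original components. Every $\sigma$-exceptional curve has $h\ge3$, hence $c_R<1/2$. So the visible ones are $(-1)$-curves with $c_R=0$.

The short arm contributes at most 1 to $b+e$. Consider a long arm. If its curve $\mathbf 2$ is counted by $b$, then that curve has $m_R=2$ and $R^2\ge-3$. It is then blown up at most once, and the arm contributes at most 2. Otherwise the arm contributes at most 3.

Hence $b+e\le8$. By (8), it remains to exclude equality.

In the case of equality, $G$ is visible, the short arm is blown up, and each long arm contains three exceptional $(-1)$-curves. Next to $G$, each long arm then begins with self-intersections $(-1,-3)$ or $(-1,-2,-3)$. By (5), the second curve has coefficient at least $1/3$ in the first case and at least $1/5$ in the second.

Since $P$ is positive on the first curve, we get $m_G\le2$ in the first case and $m_G\le4$ in the second. If the first case occurs, then $G^2\le-7$. If both long arms are of the second kind, then $G^2\le-9$. Either way this contradicts $G^2>-2m_G$.

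**Step 5: type $II^*$.** Now $Y$ has a unique section and no other reducible fibre. Contract the rest of the long arm, and then the two short arms. We obtain a morphism $X\to T$ onto a Gorenstein surface of Picard number one.

On $T$ we have $-K_T\sim C\sim6G$ and $G^2=1/6$. The curve $G$ passes through an $A_1$ point and an $A_2$ point, and it meets $C$ transversally at one smooth point. Every curve contracted by $X\to T$ maps to a point of $G$. We must show that at most eight of these curves are visible.

Let $R$ be a visible one, with centre $p\in G$, and put $w=w_R$. Let $j\in\{1,2,3\}$ be the order of the local fundamental group at $p$. Put $B=\frac56C+G$.

*Claim: $A_B(w)<1$.*

Since $P'$ is big, it has an effective representative containing $R$. Add $\frac56C+N$ and push forward to $T$. The result has log discrepancy less than 1 at $w$. It has the form
$$\tfrac56C+\lambda G+(1-\lambda)D',$$
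where $0\le\lambda\le1$, and $D'\equiv G$ is effective and does not contain $G$. Log discrepancies are affine in $\lambda$, so we may assume that $A_{\frac56C+D'}(w)<1$.

By (F3) in the local chart, $w(D')\le\frac j6A_G(w)$. If $p\in C$, then $j=1$ and $w(C)\le A_G(w)$. This gives
$$A_{\frac56C+D'}(w)\ge A(w)-A_G(w)=w(G)\ge1,$$
a contradiction. If $p\notin C$, then $1>A(w)-w(D')\ge A(w)/2$. So the integer $A(w)$ equals 1, and $A_B(w)<1$. This proves the claim.

Choose a curve germ $\Theta$ at $p$ such that $G+\Theta$ is a toric boundary, taking $\Theta=C$ if $p\in C$. Put $\theta=1/6$ if $p\in C$, and $\theta=1$ otherwise. Then
$$A_B(w)=A_{G+\Theta}(w)+\theta\, w(\Theta).$$
By the claim and (F4), $w$ is monomial and $\theta\, w(\Theta)<1$. Since $w(\Theta)\in\frac1j\mathbb Z_{>0}$, there are five possible values of $w(\Theta)$ at $C\cap G$, two at the $A_2$ point, one at the $A_1$ point, and none elsewhere.

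Fix $p$ and one such value $y$. The monomial valuations with $w(\Theta)=y$ form a half-line starting at $y\operatorname{ord}_\Theta$. On it, $A_\Gamma$ is convex and starts at a value at most $\theta y<1$. So $A_\Gamma$ takes the value 1 at most once. By (6), there are at most $5+2+1=8$ visible exceptional curves. ∎

**Proposition 5.2.** *If $m=g=3$, then $\rho(S)\le2$.*

*Proof.* We may assume $X\ne\mathbb P^2$. Choose a ruling with fibre $F$. The divisor $M=-3K-2C$ is big on $X$ and on every contraction of $X$, so $C\cdot F=2$.

Each reducible fibre contains either two $(-1)$-curves or a $(-1)$-curve of multiplicity at least 2. So it contains a $(-1)$-curve that meets $C$ at most once. We can therefore contract $X$ to $T=\mathbb F_n$ while keeping $C$ smooth. Choose such a contraction with $n$ maximal, and let $E$ be the section with $E^2=-n$. Then
$$C\sim2E+(n+4)F,\qquad C\cdot E=4-n,\qquad M\sim2E+(n-2)F .$$
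So $n\in\{3,4\}$. Below, primes denote strict transforms of fibres through blown-up points.

Let $n=3$. Blowing up $C\cap E$ would contradict the maximality of $n$. After blowing up any other point, $M$ is at most $2E+F'$, which has negative definite support. So $X=T$, and we are done.

Let $n=4$. After blowing up a point outside $C\cup E$, we have $M\le2E+2F'$. After blowing up points of $C\cup E$ in two different fibres, we have $M\sim2E+F_1'+F_2'$. Neither divisor is big. So all blow-ups lie over one fibre $F_0$.

On $T$, write
$$\Gamma=\tfrac23C+(\tfrac23-t)E+cF_0+\Gamma',$$
where $\Gamma'\ge0$ contains neither $E$ nor $F_0$. Then $\Gamma'\cdot F=t>0$ and
$$\Gamma'\cdot E=\tfrac23-c-4t\ge0.\tag{9}$$
So the coefficient of $E$ lies in $[\frac12,\frac23)$. If $E$ were visible, this coefficient would be $\frac12$. That forces $\Gamma'\cdot E=0$, although $H$ meets $E$. Thus $E$ is not visible, and $\rho(S)$ is at most the number of visible curves over $F_0$.

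Let $w=w_R$ for such a curve. Put
$$B=\tfrac23(C+E+F_0),\qquad \mu=w(F_0)\ge1,\qquad u=A_{E+F_0}(w).$$
By (F3), $0\le w(\Gamma')\le tA_{F_0}(w)$. Together with (6) and (9), this gives
$$1=A_B(w)+t\,w(E)+(\tfrac23-c)\mu-w(\Gamma')\ \ge\ A_B(w)+t(4\mu-u).\tag{10}$$
The pair $(T,C+E+\frac12F_0)$ is log canonical, so $A_B(w)\ge u/3$. If $u\ge4\mu$, then since $t\le 1/6$ the right side of (10) is at least $4\mu/3>1$. Hence $u<4\mu$, and so $A_B(w)<1$.

We list all valuations centred on $F_0$ with $A_B<1$. When $F_0$ is tangent to $C$, let $V$ be the second exceptional curve of the minimal log resolution of the tangency.

| $w$ | $A_B(w)$ | $\mu$ | $A_{F_0}(w)$ | range of $c$ |
|---|---|---|---|---|
| $\operatorname{ord}_{F_0}$ | $1/3$ | 1 | 0 | $c=0$ |
| blow-up of a point of $C\cap F_0$ | $2/3$ | 1 | 1 | $0<c<1/3$ |
| $\operatorname{ord}_V$ | $1/3$ | 2 | 1 | $0<c<1/3$ |
| blow-up of $E\cap F_0$ | $2/3$ | 1 | 1 | $1/3\le c\le2/5$ |
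| blow-up of $V\cap C$ | $2/3$ | 2 | 2 | $4/9\le c\le1/2$ |
| $2\operatorname{ord}_{F_0}$ | $2/3$ | 2 | 0 | $c=1/2$ |
| blow-up of $V\cap F_0$ | $2/3$ | 3 | 1 | $c\ge6/11$ |
| $2\operatorname{ord}_V$ | $2/3$ | 4 | 2 | $c\ge4/7$ |

The last column follows from the equality in (10), the bounds on $w(\Gamma')$, and (9). The strict upper bounds use $w(\Gamma')>0$, which holds for exceptional $R$ because $H$ meets $R$.

The second and third rows together contain exactly two valuations, whether or not $F_0$ is tangent to $C$. So each value of $c$ allows at most two visible curves. ∎

## 6. Proof of Theorem A

*Necessity.* The condition on $w_2$ was noted in §2.1. The list of torsion groups, the restriction for $30\mid m$, and the rank bounds for $(\mathbb Z/4)^4$, $(\mathbb Z/5)^4$ and $(\mathbb Z/3)^8$ are Kollár's results quoted in §1. The remaining bounds follow from (1) and Propositions 5.1 and 5.2.

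*Sufficiency.* For $k=0$ the manifold is spin and Sasaki–Einstein by [PW]. For $k\ge1$, Section 4 realizes every entry of the table by a spin pre-SE manifold and by a non-spin manifold. The non-spin cases omitted in §4.3 are covered by §4.1 and §4.2. The one omitted in §4.2 is covered by §4.3. The Smale–Barden classification completes the proof. ∎

## 7. Proof of Theorem C

**Step 1: reduction to an orbifold.** The structure is quasi-regular. Otherwise the closure of the Reeb flow is a torus of dimension at least 2. A nearby quasi-regular structure then has a base with a nontrivial $\mathbb C^*$-action preserving $\Delta$. This action fixes the nonrational curve $C$ pointwise. So the base is birational to $C\times\mathbb P^1$, which contradicts its rationality.

Thus $(S,\Delta)$ is Kähler–Einstein and $\Delta\ge\frac23C$. By §2.2,
$$\tau(G)\le3A_\Delta(G)\quad\text{for every prime divisor }G\text{ over }S.\tag{11}$$
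We must bound $\rho(S)$.

We will use the following observation. If $C\subset\mathbb F_n$ is nonrational and $-(K+\frac23C)$ is big, then $C\cdot F=2$, and $C\cdot E\ge0$ forces $n\le5$. So $\operatorname{vol}(-K_{\mathbb F_n})\le49/5$. Passing to the minimal resolution and then to a minimal model, we obtain:

$(*)$ *If a rational klt surface contains a nonrational curve $C$ with $-(K+\frac23C)$ big, then $\operatorname{vol}(-K)<10$.*

**Step 2: a complement.** By boundedness of complements [Bi, Theorem 1.7], there is a universal integer $N$ and a divisor $B\ge\Delta$ such that $(S,B)$ is log canonical and $N(K_S+B)\sim0$. On $X$ we have $B\ge\Delta_X\ge0$.

Suppose $C$ has coefficient 1 in $B$. Since $|K_X+C|\neq\emptyset$, we get $B=C\equiv-K_X$ on $X$. Then $C$ is big and $\rho(X)\le9$. So we may assume that the coefficient of $C$ is less than 1.

On a log resolution, no two curves of coefficient 1 in $B$ meet. Otherwise $(S,B)$ would have coregularity zero. By [FFMP, Theorem 4], there would then be a log canonical $B^+\ge\Delta$ of coregularity zero with $2(K_S+B^+)\sim0$. The curve $C$ would have coefficient 1 in $B^+$, so $B^+=C$ on $X$. But $(X,C)$ has coregularity one.

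**Step 3: counting visible curves.** Contract $X$ to $T=\mathbb P^2$ or $T=\mathbb F_n$ with $n\le5$. The divisors $NB\in|-NK_T|$ form a bounded family. So $(T,B)$ has a log resolution $Y$ on which the exceptional curves and the transform of $B$ form a simple normal crossing divisor $\Theta$ with boundedly many components and nodes. It suffices to bound the number of visible curves $R$ whose centre on $Y$ is a point $p$.

Choose coordinate curves $\Theta_1,\Theta_2$ at $p$ that include the branches of $\Theta$. Put $\theta_i=A_B(\Theta_i)$, numbered so that $\theta_1\le\theta_2$. By Step 2, $\theta_2\ge1/N$. For $w=w_R$ we have
$$1\ge A_B(w)=A_{\Theta_1+\Theta_2}(w)+\theta_1w(\Theta_1)+\theta_2w(\Theta_2).\tag{12}$$
So $w$ is monomial and $w(\Theta_2)\le N$.

On each line $w(\Theta_2)=\text{const}$, the function $A_\Gamma$ is convex. It has a corner at $w_R$: since $H$ meets $R$ at a general point, the $w_R$-initial form of the equation of $H$ is not a monomial. By (6), each line therefore carries at most two visible curves. So each point $p$ carries at most $2N$.

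If $p$ is not a node of $\Theta$, then one of the $\theta_i$ equals 1. By (12), $p$ then lies on a component $G$ of $\Theta$ with $A_B(G)=0$. Fix such a $G$, and let $p_1,\dots,p_r\in G$ be the centres of visible curves that are not nodes of $\Theta$. It remains to bound $r$.

**Step 4: $r\le30$.** If $G$ is not a curve on $X$, blow up its successive centres until it is, and keep the name $X$. At each centre $B$ has multiplicity greater than 1, since otherwise the pair would be canonical there. So the new curves have positive coefficient in $B$.

Consequently $(1-\epsilon)B+\epsilon\Delta_X$ is an effective klt boundary for small $\epsilon>0$, and its anti-log-canonical class is $\epsilon P$. Thus $X$ is of Fano type and $-(K_X+\frac23C)$ is big. Moreover $P\equiv B-\Delta_X$. This divisor is effective, is supported in $\operatorname{Supp}B$, and has coefficient $a=A_\Delta(G)>0$ along $G$.

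Both $X$ and $Y$ are iterated point blow-ups of $T$. So there is a contraction $X\to X'$ of exactly the curves centred at the $p_j$, and $X'$ agrees with $Y$ near each $p_j$. In particular, $B=G$ near these points of $X'$. The self-intersection of $G$ on $X'$ exceeds that on $X$ by at least $r$.

Put $\tau=\tau(G)\ge a$. For $0\le t\le\tau$, let $P-tG=P_t+N_t$ be the Zariski decomposition on $X$. Since $P$ is nef, $G\not\subset\operatorname{Supp}N_t$. The function $\varphi(t)=P_t\cdot G$ is continuous and piecewise linear, with
$$\varphi'(t)=-G_t^2,$$
where $G_t$ is the image of $G$ on the surface obtained by contracting $\operatorname{Supp}N_t$.

On that surface, $-K-G_t\equiv B-G_t$ is effective. So $(*)$ gives $G_t^2<10$.

For $t<a$ we can do better. In this range $N_t\le B-\Delta_X-tG$, so $\operatorname{Supp}N_t$ consists of components of $B$ other than $G$. Its image in $X'$ therefore misses all the $p_j$. Contracting it on $X'$ and applying $(*)$ again gives $G_t^2+r<10$.

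Next we show that $\varphi(\tau)=0$. The divisor $P_\tau$ is semiample and has square zero. If $P_\tau\cdot G>0$, it defines a ruling whose fibre $F$ meets $G$. Since $C$ is nonrational, $C\cdot F\ge2$. This gives the contradiction
$$2=B\cdot F\ge1+\tfrac23\cdot2 .$$

Integrating $\varphi'$ over $[0,\tau]$, we obtain
$$0=\varphi(\tau)\ge\varphi(0)+ra-10\tau\ge ra-10\tau .$$
By (11), $\tau\le3a$. Hence $r\le30$, and Theorem C follows. ∎

*Proof of Corollary D.* A simply connected Sasaki–Einstein manifold is spin and positive, so Theorems A and C give the restrictions. Existence follows from [K3] in the torsion-free case and from [PW] when $k=0$. The other cases follow from Theorem B and §§4.1–4.2. ∎
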